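\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\providecommand{\keywords}[1]{\smallskip\noindent\textbf{\emph{Keywords:}} #1}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{On boundary sets and mixing of self-affine and pinwheel tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The boundary set of a tiling at a vector $v$ collects the pairs of patches seen at two points differing by $v$. The tiling is topologically mixing when these sets fill up as $v$ grows. In 2005, Kenyon, Sadun and Solomyak asked whether a substitution tiling of dimension at least two can have this property, and whether the pinwheel tiling has it. We answer both questions positively.

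For self-affine tilings whose expansion has exactly one further expanding conjugate, we show that topological mixing holds if and only if an associated height function has no period. In particular, a self-similar tiling of the plane with a non-real cubic expansion is topologically mixing if and only if this expansion is not a complex Pisot number. We then construct topologically mixing substitution actions of $\R^d$ and $\Z^d$ for every $d\ge2$. In the last part, we show that the pinwheel tiling is strongly mixing, and even mixing of all orders.
\end{abstract}

\keywords{Boundary sets, Self-affine tilings, Topological mixing, Galois conjugates, Pinwheel tiling}

\section{Introduction}

Let $\cT$ be a tiling of $\R^d$. Take a screen with two round holes and slide it over $\cT$ without turning it. Each position of the screen shows two patches and hides everything between them. If the holes are far apart, one may expect that the first patch puts no constraint on the second. For a tiling built by a rigid hierarchical rule, it is not clear that this can ever happen.

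We write $B_r$ for the closed ball of radius $r$ about the origin, and $[\cT]_r$ for the set of tiles of $\cT$ meeting $B_r$.

\begin{definition}
For $r>0$ and $v\in\R^d$, the \emph{$r$-boundary set} of $\cT$ at $v$ is
\[
\partial_{\cT,r}[v]:=\{([\cT-x]_r,\ [\cT-x-v]_r)\mid x\in\R^d\}.
\]
Let $\Omega$ be the closure of the set of translates of $\cT$. We say that $\cT$ is \emph{topologically mixing} if, for all non-empty open sets $U,U'\subset\Omega$ and all $v$ outside a bounded set, some $\cS\in U$ satisfies $\cS-v\in U'$.
\end{definition}

Topological mixing thus means that, for each $r$, the set $\partial_{\cT,r}[v]$ becomes dense among all pairs of patches as $|v|\to\infty$. The first example shows a difficulty that does not exist on the line.

\begin{example}\label{ex:product}
The substitution $a\mapsto abbb$, $b\mapsto a$ defines a self-similar tiling of $\R$, which is weakly mixing and topologically mixing \cite{KSS}. Its Cartesian square is a weakly mixing tiling of $\R^2$ by rectangles. For a horizontal vector $v$, both holes of the screen show the same rows of rectangles. So the square is not topologically mixing.
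\end{example}

\subsection{Motivation and related work}

Dekking and Keane \cite{DK} proved that substitution subshifts are never strongly mixing, and that some of them are topologically mixing. Kenyon, Sadun and Solomyak \cite{KSS} showed that, on two letters and for a second eigenvalue of modulus greater than~$1$, topological mixing is equivalent to weak mixing. Their theorem was extended to random substitutions in \cite{MRST}.

Question~3 of \cite{KSS} is about higher dimensions. Its authors knew no topologically mixing substitution action of $\Z^d$ or $\R^d$ with $d\ge2$. They asked whether the pinwheel tiling of Conway and Radin \cite{Radin94} is one, and they recalled the well-known problem of whether this tiling is strongly mixing.

The question concerns two kinds of tilings. Self-affine tilings have finitely many tiles up to translation. They are never strongly mixing, and their eigenvalues were described by Solomyak \cite{Sol97}. We know of no earlier proof of topological mixing for such a tiling with $d\ge2$. The pinwheel has tiles in infinitely many orientations. Radin \cite{Radin95} proved that it has no non-trivial eigenvalue, and weak mixing is also what is recorded for it in the recent paper \cite{Bjorklund}. For the related question of decay at infinity in diffraction theory, see \cite{Korfanty}.

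Our starting point is the study by Rigo, Stipulanti and Whiteland \cite{RSW} of the boundary sets of infinite words, a notion due to Chen and Wen \cite{ChenWen}. They sort the pairs of positions at distance $n$ by the state reached when adding $n$ to the first position, that is, by a carry. Finitely many carries make the boundary sequence automatic. They also give a numeration system where automaticity fails because its recurrence has a second root of modulus greater than $1$. For Sturmian words, they read the boundary sets from an irrational rotation. Similar features appear in our proof that boundary sets are large. A second expanding root produces many carries, and an irrational flow on a torus spreads them over a set of positive measure.

\subsection{Our contributions}

In Theorem~\ref{thm:criterion}, we characterize topological mixing for the self-affine tilings of $\R^d$ with one expanding conjugate (Definition~\ref{def:one}). In the plane, with a non-real expansion, the criterion depends on the expansion alone: see Corollary~\ref{cor:plane}. This is a planar counterpart of the two-letter theorem of \cite{KSS}. As in that paper, an intermediate value argument is applied to a lift of the tiling. The lift and its height function come from the work of Thurston \cite{Thurston} and Kenyon \cite{Kenyon}. The step from many carries to full boundary sets is a comparison of measures (Lemmas~\ref{lem:many} and~\ref{lem:few}).

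In Theorem~\ref{thm:examples} and Proposition~\ref{prop:Zd}, we construct topologically mixing substitution actions of $\R^d$ and $\Z^d$ for every $d\ge2$.

In Corollary~\ref{cor:pinwheel}, we show that the pinwheel is mixing of all orders, both for its invariant measure and topologically. This part is short. It applies two classical arguments from the theory of Lie group actions, those of Howe and Moore \cite{HM} and of Mozes \cite{Mozes}, and we claim no novelty for the method. Together, these results answer every part of \cite[Question~3]{KSS}.

\section{Preliminaries}

\subsection{Self-affine tilings}

We follow \cite{Sol97}. A tile is a labelled compact set that is the closure of its interior. A tiling has \emph{finite local complexity} if it has, up to translation, finitely many patches of each bounded diameter. It is \emph{repetitive} if each patch reappears along a relatively dense set of translations. Two tilings are close if they agree on a large ball after a small translation.

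Let $\phi$ be a linear map of $\R^d$ whose eigenvalues have modulus greater than $1$. A repetitive tiling $\cT$ with finite local complexity is \emph{self-affine with expansion $\phi$} if, for each tile $T$, the set $\phi T$ is covered exactly by a patch $\omega(T)$ of $\cT$, and $\omega(T+x)=\omega(T)+\phi x$ whenever $T,T+x\in\cT$. Such an $x$ is called a \emph{return vector}. The substitution $\omega$ extends to $\Omega$, and $\omega(\cT-x)=\cT-\phi x$ for all $x\in\R^d$.

\begin{theorem}[\cite{Sol97}]\label{thm:sol}
For a self-affine tiling, the action of $\R^d$ on $\Omega$ is minimal and has a unique invariant probability measure $\mu$. If $\xi\in\R^d$ is an eigenvalue of the action on $L^2(\mu)$, then $\langle\xi,\phi^nx\rangle\to0$ modulo $1$ for every return vector $x$.
\end{theorem}

Choose one tile in each patch $\omega(T)$, consistently under translation. Starting from $T_0=T$, these choices give tiles $T_{n+1}\in\omega(T_n)$. The \emph{control point} of $T$ is the unique point of $\bigcap_n\phi^{-n}T_n$. The set $\cC$ of control points satisfies $\phi\cC\subset\cC$, and $\cC-\cC$ has finitely many points in each ball. We let $y(x)$ denote a control point nearest to $x$, and we fix $R$ such that $|y(x)-x|\le R$ for all $x$.

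\subsection{Heights}

The group $\Lambda$ generated by $\cC$ is finitely generated, so it is a lattice in $W:=\Lambda\otimes\R$. The map $\phi$ induces a linear map $M$ of $W$ with $M\Lambda\subset\Lambda$. The inclusion $\Lambda\subset\R^d$ extends to a linear surjection $\pi\colon W\to\R^d$ with $\pi M=\phi\pi$.

\begin{definition}\label{def:one}
The tiling $\cT$ has \emph{one expanding conjugate} if the characteristic polynomial of $M$ is irreducible over $\mathbb{Q}$, one eigenvalue $\beta$ of $M$ on $\ker\pi$ has modulus greater than $1$, and the other eigenvalues on $\ker\pi$ have modulus less than $1$.
\end{definition}

In this case $\beta$ is real and all eigenvalues of $M$ are simple. We obtain coordinates $(\pi,h,q)$ on $W$ in which $M$ acts by $\phi$ on the first, by $\beta$ on the second, and by a map of spectral radius less than $1$ on the third (which may be absent). We call $h$ the \emph{height}. The vector $e:=(0,1,0)$ is an eigenvector of $M$.

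\begin{lemma}\label{lem:flow}
Let $M$ map a lattice $\Lambda\subset W$ into itself and have an irreducible characteristic polynomial. Let $e$ be a real eigenvector of $M$. No non-zero linear form that is rational on $\Lambda$ vanishes at $e$. For each $\varepsilon>0$, every sufficiently long segment parallel to $e$ passes within $\varepsilon$ of $\Lambda$.
\end{lemma}

\begin{proof}
The rational forms vanishing at $e$ make up a proper rational subspace, stable under composition with $M$. It is zero by irreducibility. By Kronecker's theorem, the flow along $e$ is minimal on the compact torus $W/\Lambda$. This gives the second claim.
\end{proof}

\begin{lemma}\label{lem:height}
Let $\cT$ have one expanding conjugate. Then $q$ is bounded on $\cC$. Moreover, there is a uniformly continuous function $G\colon\R^d\to\R$ such that $G\circ\phi=\beta G$, $G=h$ on $\cC$, and $G(x)-h(y(x))$ is bounded.
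\end{lemma}

\begin{proof}
For $y_0\in\cC$, set $y_{j+1}=y(\phi^{-1}y_j)$. The vectors $y_j-\phi y_{j+1}$ lie in a fixed finite set. Since $\phi$ is expanding, $y_n$ lies in another fixed finite set for all large $n$. Applying $q$ to
\[
y_0=\sum_{j<n}M^j(y_j-My_{j+1})+M^ny_n
\]
gives a bound independent of $y_0$.

Set $g(x)=h(y(x))$. The control points $y(\phi x)$ and $\phi y(x)$ are at bounded distance, so $g\circ\phi-\beta g$ is bounded. Hence $\beta^{-n}g\circ\phi^n$ converges uniformly to a function $G$ with $G-g$ bounded and $G\circ\phi=\beta G$. As $\phi\cC\subset\cC$, we have $G=h$ on $\cC$. There is a constant $C$ such that $|G(x)-G(x')|\le C$ when $|x-x'|\le1$, because $g$ has this property. Therefore $|G(x)-G(x')|\le C|\beta|^{-n}$ when $|\phi^n(x-x')|\le1$.
\end{proof}

We call $G$ the \emph{height function}. For $w\in\R^d$, the values of $x\mapsto G(x+w)-G(x)$ form an interval, whose length we denote by $\osc(w)\in[0,\infty]$. We say that $w$ is a \emph{period} of $G$ if $\osc(w)=0$.

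\begin{lemma}\label{lem:osc}
Let $G\colon\R^d\to\R$ be continuous, with $G\circ\phi=\beta G$ and $|\beta|>1$. The periods of $G$ form a $\phi$-invariant linear subspace. If this subspace is zero, then $\osc(w)\to\infty$ as $|w|\to\infty$.
\end{lemma}

\begin{proof}
We have $\osc(\phi w)=|\beta|\osc(w)$. So the periods form a closed subgroup $P$ with $\phi P=P$. The identity component $P_0$ is an invariant subspace. The discrete group $P/P_0$ is stable under $\phi^{-1}$, whose powers tend to zero, so it is trivial.

Assume that $P=0$. The function $\osc$ is lower semicontinuous, so it has a positive lower bound on the compact set $K=\{w\mid 1\le|w|\le\|\phi\|\}$. Every $w$ with $|w|\ge1$ lies in some $\phi^nK$ with $n\ge0$, and $n\to\infty$ as $|w|\to\infty$.
\end{proof}

\section{On the boundary sets of self-affine tilings}

We first prove the general criterion, and then make it explicit in the plane.

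\subsection{Tilings with one expanding conjugate}

\begin{theorem}\label{thm:criterion}
A self-affine tiling of $\R^d$ with one expanding conjugate is weakly mixing. It is topologically mixing if and only if its height function has no non-zero period.
\end{theorem}

We fix such a tiling. Weak mixing follows from Theorem~\ref{thm:sol} by the classical argument of Pisot.

\begin{lemma}\label{lem:wm}
The action of $\R^d$ on $(\Omega,\mu)$ is weakly mixing.
\end{lemma}

\begin{proof}
Let $\xi$ be an eigenvalue, and let $\theta$ be the linear form $\langle\xi,\pi(\cdot)\rangle$ on $W$. The return vectors generate a non-zero $M$-invariant subgroup $\Lambda_0$ of $\Lambda$, which has finite index by irreducibility. By Theorem~\ref{thm:sol}, we can write $\theta M^n=k_n+\eta_n$, where the form $k_n$ is integral on $\Lambda_0$ and $\eta_n\to0$. The form $k_{n+1}-k_nM$ is integral on $\Lambda_0$ and tends to zero. Hence $\eta_{n+1}=\eta_nM$ for large $n$.

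As $|\beta|>1$ and $\eta_n\to0$, it follows that $\eta_n(e)=0$ for large $n$. Since $\theta(e)=0$, we get $k_n(e)=0$, and so $k_n=0$ by Lemma~\ref{lem:flow}. Thus $\theta M^n\to0$. This forces $\xi=0$, because $\phi$ is expanding.
\end{proof}

Adding $w$ to a control point leads near another control point. We record the possible errors.

\begin{definition}
The set of \emph{carries} of $w\in\R^d$ is
\[
F(w):=\{y'-y-w\mid y,y'\in\cC\}\cap B_{2R}.
\]
\end{definition}

The tiling $\cT$ is the image of itself under $\omega^t$. So $F(\phi^{-t}v)$ lists the offsets between the supertiles of level $t$ found under the two holes of the screen, after rescaling. The next two lemmas bound this set from below and from above.

\begin{lemma}\label{lem:many}
Assume that $G$ has no non-zero period. There is a finite set $\Sigma\subset\R^d$ such that, for each $\varepsilon\in(0,1)$ and all $w$ outside a bounded set,
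\[
B_1\subset F(w)+\Sigma+B_\varepsilon.
\]
\end{lemma}

\begin{proof}
For $x\in\R^d$, set $\gamma(x)=y(x+w)-y(x)\in\Lambda$. Then $\gamma(x)-w\in F(w)$. By Lemma~\ref{lem:height}, there is a constant $C$, independent of $x$ and $w$, such that
\[
|q(\gamma(x))|\le C\quad\text{and}\quad |h(\gamma(x))-G(x+w)+G(x)|\le C.
\]
Let $J$ be the interval of values of $G(\cdot+w)-G$. By Lemma~\ref{lem:osc}, it is arbitrarily long when $|w|$ is large. By Lemma~\ref{lem:flow}, for all large $w$ and every $z\in B_1$, there is then some $\delta\in\Lambda$ with
\[
|\pi(\delta)-w-z|\le\varepsilon,\qquad h(\delta)\in J,\qquad |q(\delta)|\le1.
\]
Choose $x$ with $G(x+w)-G(x)=h(\delta)$. The three coordinates of $\delta-\gamma(x)$ are bounded by $2R+2$, $C$ and $C+1$. Let $\Sigma$ be the finite set of elements of $\Lambda$ satisfying these bounds, seen in $\R^d$. Then $z\in(\gamma(x)-w)+\Sigma+B_\varepsilon$.
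\end{proof}

Given non-empty open sets $U,U'\subset\Omega$, we say that $v$ is \emph{missing} if no $\cS\in U$ satisfies $\cS-v\in U'$.

\begin{lemma}\label{lem:few}
For all non-empty open $U,U'$ and all $\eta>0$, there are an integer $t\ge0$ and a compact set $Z$ with $\vol(Z)<\eta$ such that $F(\phi^{-t}v)\subset Z$ for every missing $v$.
\end{lemma}

\begin{proof}
Choose non-zero continuous functions $a,b\ge0$ on $\Omega$, supported in $U$ and $U'$ respectively, whose values at $\cS$ depend only on $[\cS]_\rho$ for some $\rho$. For instance, take a patch $\mathcal{P}$ and sum a narrow bump function over the vectors $x$ with $\mathcal{P}+x\subset\cS$. By minimality, the integrals $\mu(a)$ and $\mu(b)$ are positive.

Let $y_1,\ldots,y_m\in\cC$ represent the finitely many patches $[\cT-y]_{2R+2}$ with $y\in\cC$. For $f\in B_{2R}$, set
\[
K^t_{ij}(f):=\int_{B_1}a\bigl(\cT-\phi^t(y_i+z)\bigr)\,b\bigl(\cT-\phi^t(y_j+z-f)\bigr)\,dz.
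\]
These functions are continuous. Let $Z_t$ be the union over $i,j$ of their zero sets.

\medskip\noindent
$\bullet$ The carries of missing vectors lie in $Z_t$.

Take $t$ so large that $\phi^tB_1\supset B_\rho$. Let $v$ be missing, and let $f=y'-y-\phi^{-t}v$ be a carry of $\phi^{-t}v$. For $z\in B_1$, the points $\phi^t(y+z)$ and $\phi^t(y'+z-f)$ differ by $v$. Hence
\[
a\bigl(\cT-\phi^t(y+z)\bigr)\,b\bigl(\cT-\phi^t(y'+z-f)\bigr)=0.
\]
We have $\cT-\phi^ty=\omega^t(\cT-y)$, and both $z$ and $z-f$ lie in $B_{2R+1}$. So the product is unchanged when $y$ and $y'$ are replaced by their representatives $y_i$ and $y_j$. Thus $K^t_{ij}(f)=0$.

\medskip\noindent
$\bullet$ Twisted averages tend to zero.

Put $a_0=a-\mu(a)$ and $E_t=\phi^tB_1$. We need the following uniform Wiener--Wintner estimate, in the spirit of \cite{Robinson}:
\begin{equation}\label{eq:ww}
\sup_{\cS\in\Omega,\ \xi\in\R^d}\left|\frac1{\vol(E_t)}\int_{E_t}a_0(\cS-x)\,e^{2\pi i\langle\xi,x\rangle}\,dx\right|\longrightarrow0.
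\end{equation}
The ellipsoids $E_t$ form a F\o lner sequence. For fixed $L$, averaging the integrand over the shifts $z\in B_L$ therefore changes the mean by $o(1)$, uniformly. By the Cauchy--Schwarz inequality and unique ergodicity, the upper limit of the square of the left-hand side of \eqref{eq:ww} is at most
\[
\frac1{\vol(B_L)^2}\int_{B_L}\int_{B_L}\left|\int_\Omega a_0(\cS-z)\,a_0(\cS-z')\,d\mu(\cS)\right|dz\,dz'.
\]
This tends to zero as $L\to\infty$ by Lemma~\ref{lem:wm}, which proves \eqref{eq:ww}.

\medskip\noindent
$\bullet$ The volume of $Z_t$ tends to zero.

Fix $i,j$. Let $A_t(z)=a_0(\cT-\phi^t(y_i+z))$ on $B_1$ and $A'_t(z)=b(\cT-\phi^t(y_j+z))$ on $B_{2R+1}$, both extended by zero. Then
\[
K^t_{ij}(f)=\mu(a)\int_{B_1}A'_t(z-f)\,dz+\int_{\R^d}A_t(z)A'_t(z-f)\,dz.
\]
By unique ergodicity, the first term tends to $\mu(a)\mu(b)\vol(B_1)>0$, uniformly on $B_{2R}$. By Plancherel's theorem, the second term has $L^2$ norm at most $\|\widehat{A_t}\|_\infty\|A'_t\|_2$. Here $\|A'_t\|_2$ is bounded, and $\|\widehat{A_t}\|_\infty\to0$ by \eqref{eq:ww}. Chebyshev's inequality gives $\vol(Z_t)\to0$, and we take $Z=Z_t$ with $t$ large.
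\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Weak mixing is Lemma~\ref{lem:wm}. Assume that $G$ has no non-zero period. Given $U$ and $U'$, apply Lemma~\ref{lem:few} with $\eta=\vol(B_1)/\#\Sigma$. If the missing vectors were unbounded, Lemma~\ref{lem:many} would give $B_1\subset Z+\Sigma+B_\varepsilon$ for all $\varepsilon\in(0,1)$. As $Z$ is compact, we would have $B_1\subset Z+\Sigma$, which contradicts $\vol(Z)<\eta$. So $\cT$ is topologically mixing.

Conversely, assume that $G$ has a non-zero period. By Lemma~\ref{lem:osc}, there are a unit vector $u$ and a real number $\kappa$ such that $G(x+\tau u)-G(x)=\kappa\tau$ for all $x$ and $\tau$. Let $y,y'\in\cC$ satisfy $|y'-y-\tau u|\le1$. By Lemma~\ref{lem:height}, the lattice point $y'-y$ is at bounded distance in $W$ from $(\tau u,\kappa\tau,0)$. So there is an $N\ge1$ such that
\begin{equation}\label{eq:sparse}
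\#\bigl((\cC-\cC)\cap(\tau u+B_1)\bigr)\le N\qquad\text{for all }\tau\in\R.
\end{equation}
Take $\varepsilon<1/(8N)$. Every interval of length $1$ then contains some $\tau$ for which $\tau u$ is at distance more than $2\varepsilon$ from $\cC-\cC$. Such a vector $\tau u$ is missing for $U=U'$ equal to the set of tilings with a control point at distance less than $\varepsilon$ from the origin.
\end{proof}

\subsection{Self-similar tilings of the plane}

We identify $\R^2$ with $\C$, and let $\phi$ be multiplication by a non-real number $\lambda$. We use two known results. First, for any self-affine tiling with this expansion, $\lambda$ is an algebraic integer and $\cC\subset\alpha\Z[\lambda]$ for some $\alpha\in\C$; see \cite{Sol97,LS}. Second, such a tiling exists whenever $\lambda$ is an algebraic integer with $|\lambda|>1$ whose conjugates other than $\lambda,\bar\lambda$ have modulus less than $|\lambda|$ \cite{Kenyon}. If all these conjugates have modulus less than $1$, then $\lambda$ is a \emph{complex Pisot number}.

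\begin{corollary}\label{cor:plane}
Let $\cT$ be a self-similar tiling of the plane with a non-real expansion $\lambda$. Assume that at most one conjugate of $\lambda$ other than $\lambda,\bar\lambda$ has modulus at least $1$, as is the case when $\lambda$ is cubic. Then $\cT$ is topologically mixing if and only if $\lambda$ is not a complex Pisot number.
\end{corollary}

\begin{proof}
The group $\Lambda$ is a non-zero $\Z[\lambda]$-submodule of $\alpha\Z[\lambda]$. So the characteristic polynomial of $M$ is the minimal polynomial of $\lambda$, and the eigenvalues on $\ker\pi$ are the conjugates other than $\lambda,\bar\lambda$.

If $\lambda$ is a complex Pisot number, the first part of the proof of Lemma~\ref{lem:height} shows that the component in $\ker\pi$ is bounded on $\cC$. Then \eqref{eq:sparse} holds, and $\cT$ is not topologically mixing.

Otherwise, exactly one of these conjugates, say $\beta$, has modulus at least $1$. It must be real, and it differs from $\pm1$ by irreducibility. So $\cT$ has one expanding conjugate. No real line is invariant under $\lambda$, so the space of periods of $G$ is $0$ or $\C$. In the second case, $G$ is a linear form with $G(\lambda x)=\beta G(x)$. This forces $G=0$, which is impossible since $\cC$ spans $W$. We conclude with Theorem~\ref{thm:criterion}.
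\end{proof}

\begin{example}
The polynomial $X^3+X+3$ has a real root $\beta\simeq-1.2134$ and two complex roots $\lambda,\bar\lambda$ of modulus about $1.5724$. Self-similar tilings with expansion $\lambda$ exist by \cite{Kenyon}. All of them are topologically mixing.
\end{example}

\section{Topologically mixing substitutions in every dimension}

For $d\ge3$, the expansion always has a proper invariant subspace, so periods have to be excluded by construction. We build a stepped surface in a lattice of rank $d+1$ for which this is possible.

\begin{theorem}\label{thm:examples}
For every $d\ge2$, there is a topologically mixing self-affine tiling of $\R^d$.
\end{theorem}

\subsection{A substitution on stepped surfaces}

Let $\chi(X)=\prod_{j=1}^{d+1}(X-jN)+c$ with $N$ large. By the prime number theorem, we can choose an integer $c=o(N^{d+1})$ such that $p:=|\chi(0)|$ is prime. The roots of $\chi$ are then asymptotic to $N,2N,\ldots,(d+1)N$, and they are real. We write them as $1<\beta_0<\lambda_1<\cdots<\lambda_d$. The polynomial $\chi$ is irreducible, since a proper factorization would have a monic factor with constant term $\pm1$. Also $0<|\chi'(0)|<p$.

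We embed $\Lambda:=\Z[X]/(\chi)$ as a lattice in $\R^d\times\R$ by evaluation at $(\lambda_1,\ldots,\lambda_d;\beta_0)$. We rescale it so that every point is within distance $1/4$ of $\Lambda$. The two projections are denoted by $\pi$ and $h$, and $\pi$ is injective on $\Lambda$. Lemma~\ref{lem:flow}, applied to multiplication by $X$, holds for each coordinate axis.

For a $1$-Lipschitz function $g\colon\R^d\to\R$, we define the \emph{sheet}
\[
S(g):=\{\gamma\in\Lambda\mid |h\gamma-g(\pi\gamma)|\le1\}.
\]
Every closed ball of radius $1/4$ meets $\pi S(g)$. For $\gamma,\gamma'\in S(g)$, we have
\begin{equation}\label{eq:lip}
|h\gamma-h\gamma'|\le|\pi\gamma-\pi\gamma'|+2.
\end{equation}
So $\pi S(g)$ has finite local complexity, and its points are at distance at least $4r$ from each other, for some $r\in(0,1/4]$ independent of $g$. We say that a point $\gamma$ lies \emph{over} a set $A$ if $\pi\gamma\in A$.

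\begin{lemma}\label{lem:interp}
There is a constant $C_0$, depending only on $\Lambda$, such that each sheet $S=S(g)$ determines a $C_0$-Lipschitz function $I_S$ with the following properties.
\begin{enumerate}
\item We have $|I_S-g|\le2$, and $I_S=h\gamma$ on $\pi\gamma+B_r$ for each $\gamma\in S$.
\item The value $I_S(x)$ depends only on the points of $S$ over $x+B_1$.
\item We have $I_{S-\delta}(x)=I_S(x+\pi\delta)-h\delta$ for all $\delta\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta\colon\R^d\to[0,1]$ be a Lipschitz function equal to $0$ on $B_r$ and to $1$ at distance at least $2r$ from the origin. Define $I_S(x)$ as the mean of the heights $h\gamma$, $\gamma\in S$, with weights
\[
\max(0,1-|x-\pi\gamma|)\prod_{\gamma'\in S\setminus\{\gamma\}}\vartheta(x-\pi\gamma').
\]
A point whose projection is nearest to $x$ has weight at least $3/4$. Only boundedly many points are involved near $x$, and their heights are within $2$ of $g(x)$ when their weights are non-zero. On $\pi\gamma+B_r$, only $\gamma$ has a non-zero weight. The claims follow.
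\end{proof}

For each coordinate vector $u_j$ of $\R^d$, Lemma~\ref{lem:flow} provides $\delta_j\in\Lambda$ and $\tau_j\in\R$ with
\begin{equation}\label{eq:spike}
|\pi\delta_j-\tau_ju_j|\le\frac1{8C_0}\quad\text{and}\quad \frac12<h\delta_j<1.
\end{equation}
Let $M$ be multiplication by $X^k$. It acts by $\phi=\operatorname{diag}(\lambda_1^k,\ldots,\lambda_d^k)$ on $\R^d$ and by $\beta=\beta_0^k$ on heights. Put $m=\lambda_1^k$ and $R_0=rm$. We fix $k$ so large that
\[
C_0\beta\le m,\qquad \beta\ge32,\qquad R_0\ge2+\max_j|\pi\delta_j|.
\]
The function $\beta I_S\circ\phi^{-1}$ is then $1$-Lipschitz, and we define the substitution
\[
\sigma(S):=S(\beta I_S\circ\phi^{-1}).
\]
It inflates a sheet and fills in the result by a local rule. It satisfies $\sigma(S-\delta)=\sigma(S)-M\delta$. The radii defined by $R_{t+1}=m(R_t-1)$ tend to infinity.

\begin{lemma}\label{lem:fixed}
There is a sheet $S=S(g)$ with $g=\beta I_S\circ\phi^{-1}$ that agrees with $S(0)$ over $B_{R_0}$. We have $MS\subset S$. For all $\gamma\in S$ and $t\ge0$, the sheet $S-M^{t+1}\gamma$ agrees with $S$ over $B_{R_t}$.
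\end{lemma}

\begin{proof}
Lemma~\ref{lem:interp} has two consequences. If $\gamma$ belongs to a sheet $S'$, then $\sigma(S')-M\gamma$ agrees with $S(0)$ over $B_{R_0}$; in particular $M\gamma\in\sigma(S')$. If two sheets agree over $B_{R_t}$, then their images agree over $B_{R_{t+1}}$.

Since $0\in S(0)$, the sheets $\sigma^{n+1}(S(0))$ and $\sigma^n(S(0))$ agree over $B_{R_n}$. These sheets, and the functions defining them, are therefore eventually constant on each ball. The limit is a sheet $S=S(g)$ with $g=\beta I_S\circ\phi^{-1}$, so $\sigma(S)=S$. For $\gamma\in S$, both $S-M\gamma$ and $S$ agree with $S(0)$ over $B_{R_0}$. Applying $\sigma^t$ gives the last claim.
\end{proof}

From now on, $S$ and $g$ are those of Lemma~\ref{lem:fixed}.

\begin{lemma}\label{lem:spread}
The length of the interval of values of $g(\cdot+w)-g$ tends to infinity as $|w|\to\infty$.
\end{lemma}

\begin{proof}
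We have $\beta^{-1}g\circ\phi=I_S$ and $|I_S-g|\le2$. So $\beta^{-n}g\circ\phi^n$ converges uniformly to a continuous function $G$ with
\[
G\circ\phi=\beta G,\qquad |G-g|\le4,\qquad |G-I_S|\le4/\beta.
\]
As $MS\subset S$, we have $G(\pi\gamma)=h\gamma$ for $\gamma\in S$. By Lemma~\ref{lem:osc}, it suffices to show that $G$ has no non-zero period.

A non-zero $\phi$-invariant subspace contains some $u_j$. If $\R u_j$ consists of periods, then $G(\tau u_j)=\kappa\tau$ for some $\kappa$. The relation $G\circ\phi=\beta G$ gives $\kappa\lambda_j^k=\beta\kappa$, so $\kappa=0$. The point $\delta_j$ belongs to $S(0)$ and lies over $B_{R_0}$, so it belongs to $S$. By \eqref{eq:spike}, we obtain the contradiction
\[
\frac12<h\delta_j=G(\pi\delta_j)-G(\tau_ju_j)\le\frac18+\frac8\beta<\frac12.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:diff}
Let $\delta\in\Lambda$. If $|g(x+\pi\delta)-g(x)-h\delta|\le1/2$ for some $x$, then $\delta\in S-S$.
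\end{lemma}

\begin{proof}
Take $\gamma\in\Lambda$ within $1/4$ of $(x,g(x))$. Then $|h\gamma-g(\pi\gamma)|\le1/2$ and $|h(\gamma+\delta)-g(\pi(\gamma+\delta))|\le1$.
\end{proof}

\subsection{Actions of $\R^d$ and of $\Z^d$}

We use the following theorem of Solomyak \cite{Sol05}: if a repetitive tiling $\mathcal{V}$ of finite local complexity is locally derivable from $\phi\mathcal{V}$, then it is mutually locally derivable with a self-affine tiling whose expansion is a power of $\phi$. Mutually locally derivable tilings have conjugate dynamical systems.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
The Delone set $Y:=\pi S$ has finite local complexity, and it is repetitive by Lemma~\ref{lem:fixed}. Since $\pi$ is injective on $\Lambda$, the difference of two points of $Y$ determines the difference of their heights. The identity $S=\sigma(S)$ thus shows that $Y$ is locally derivable from $\phi Y$. We apply Solomyak's theorem to the Voronoi tiling of $Y$, with cells marked by their centers. It remains to show that the orbit closure of $Y$ is topologically mixing.

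Let $U,U'$ be non-empty open subsets of it. They contain translates $Y-a$ and $Y-a'$. By Lemma~\ref{lem:fixed}, there are $t\ge1$ and $\varepsilon\in(0,1/2)$ such that, for all $\gamma\in S$ and $z\in B_\varepsilon$,
\[
Y-\phi^t\pi\gamma-a\in U\quad\text{and}\quad Y-\phi^t(\pi\gamma+z)-a'\in U'.
\]
Let $v$ be large and put $w=\phi^{-t}(v+a-a')$. By Lemmas~\ref{lem:spread} and~\ref{lem:flow}, there is some $\delta\in\Lambda$ such that $|\pi\delta-w|\le\varepsilon$ and $h\delta$ is a value of $g(\cdot+w)-g$. Lemma~\ref{lem:diff} gives $\delta=\gamma'-\gamma$ with $\gamma,\gamma'\in S$. The set $Y-\phi^t\pi\gamma-a$ lies in $U$. Its translate by $-v$ is $Y-\phi^t(\pi\gamma'+w-\pi\delta)-a'$, which lies in $U'$.
\end{proof}

On the line, one passes from a self-similar tiling to the substitution subshift by giving integer lengths to the tiles. In higher dimensions, one gives integral shapes to the tiles \cite{SW,CS}. Here this amounts to projecting $S$ along a lattice vector.

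Choose a primitive vector $\gamma_*\in\Lambda\setminus X\Lambda$ with $|\pi\gamma_*|\le|h\gamma_*|/4$ and $|h\gamma_*|\ge8$. This is possible because $\Lambda\setminus X\Lambda$ meets infinitely many rays of this cone, and the primitive vector of each such ray lies outside $X\Lambda$. Set
\[
u=\pi\gamma_*/h\gamma_*,\qquad s(\gamma)=\pi\gamma-(h\gamma)u.
\]
The group $s\Lambda\cong\Lambda/\Z\gamma_*$ is a lattice in $\R^d$, which we identify with $\Z^d$. By \eqref{eq:lip}, the map $s$ is injective on $S$. We define a $d$-dimensional word $\mathbf{x}$ on a finite alphabet. For $\gamma\in S$, the letter at $s(\gamma)$ is the part of $S-\gamma$ over $B_1$. All other sites carry a blank. Any two points of $S$ are joined by a chain in $S$ with steps over $B_1$, so $\mathbf{x}$ is a faithful coding of the fixed point $S$.

\begin{proposition}\label{prop:Zd}
The $\Z^d$-subshift generated by $\mathbf{x}$ is infinite, minimal and topologically mixing.
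\end{proposition}

\begin{proof}
By \eqref{eq:lip}, we have $|s\gamma-s\gamma'|\ge\frac34|\pi\gamma-\pi\gamma'|-\frac12$ on $S$. By Lemma~\ref{lem:fixed}, each finite pattern of $\mathbf{x}$ therefore reappears after every shift in $sM^tS$, for $t$ large. This set is relatively dense, since $x\mapsto x-g(x)u$ is a bi-Lipschitz map of $\R^d$ onto itself. Minimality follows.

For topological mixing, it now suffices to fix $t$ and to show that $sM^t(S-S)$ contains all but finitely many points of $s\Lambda$.

We first check that $sM^t\Lambda=s\Lambda$. The ring $A=\Lambda/M^t\Lambda$ is a finite local ring with maximal ideal $XA$ and residue field $\Z/p\Z$. The relation $\chi(X)=0$ reads $\pm p=X(\chi'(0)+\cdots)$. The last factor is a unit of $A$ because $p\nmid\chi'(0)$, so $XA=pA$. Hence the additive group of $A$ is a cyclic $p$-group, generated by any element outside $XA$. Thus $\Z\gamma_*+M^t\Lambda=\Lambda$, as required.

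The kernel of $sM^t$ on $\Lambda$ is generated by a vector $\delta_*$ parallel to $M^{-t}\gamma_*$. As $\beta\le m$, it satisfies $|\pi\delta_*|\le|h\delta_*|/4$. Let $v=sM^t\delta_0$ with $\delta_0\in\Lambda$. For each $x\in\R^d$, the equation
\[
g(x+\pi\delta_0+\tau\pi\delta_*)-g(x)=h\delta_0+\tau h\delta_*
\]
has a unique real solution $\tau(x)$, by the contraction principle, and it depends continuously on $x$. If some $\tau(x)$ is an integer, then $\delta_0+\tau(x)\delta_*\in S-S$ by Lemma~\ref{lem:diff}, and $v\in sM^t(S-S)$.

Otherwise, after adding a multiple of $\delta_*$ to $\delta_0$, we have $0<\tau(x)<1$ for all $x$. Then
\[
|g(x+\pi\delta_0)-g(x)-h\delta_0|\le2|h\delta_*|\qquad\text{for all }x.
\]
By Lemma~\ref{lem:spread}, this bounds $\pi\delta_0$ independently of $v$. It then bounds $h\delta_0$ as well, which leaves finitely many $v$.

Finally, a lattice point within $1/4$ of $(0,3/4)$ belongs to $S$ but not to $S-\delta_1$. So $\mathbf{x}$ has different letters at $0$ and $s(\delta_1)$. A topologically mixing subshift with more than one point is infinite.
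\end{proof}

\section{On the boundary sets of the pinwheel tiling}

The pinwheel substitution \cite{Radin94} cuts a right triangle with legs in ratio $1:2$ into five congruent copies of a similar triangle. Its tiles occur in infinitely many orientations. Two such tilings are therefore considered close if they agree on a large ball after a small translation and a small rotation. The resulting space $\Omega$ is compact and metrizable, and the direct isometries of the plane act continuously on it. The action of the translations is minimal and uniquely ergodic; see \cite{Radin95,MPS} and \cite[Thm.~6]{BFG}.

An action of $\R^d$ is \emph{mixing of all orders} if, for every $k\ge2$ and all measurable sets $A_1,\ldots,A_k$,
\[
\mu\Bigl(\bigcap_{j=1}^k(A_j+v_j)\Bigr)\longrightarrow\prod_{j=1}^k\mu(A_j)\qquad\text{as }\min_{i\ne j}|v_i-v_j|\to\infty.
\]
The case $k=2$ is strong mixing.

\begin{theorem}\label{thm:iso}
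Let $d\ge2$, and let the direct isometries of $\R^d$ act continuously on a compact metric space $\Omega$. If the action of the translations is uniquely ergodic, then it is mixing of all orders.
\end{theorem}

\begin{proof}
Rotations normalize the translations, so they preserve the unique invariant measure $\mu$. We use induction on $k$.

\medskip\noindent
$\bullet$ The case $k=2$.

By the Peter--Weyl theorem, the finite-dimensional rotation-invariant subspaces span a dense subspace of the functions of mean zero in $L^2(\mu)$. Let $a_1,\ldots,a_n$ be an orthonormal basis of one of them. The function $v\mapsto\sum_i\langle a_i(\cdot-v),a_i\rangle$ is a trace, so it is invariant under rotations. It is the Fourier transform of the sum $\nu$ of the spectral measures of the $a_i$. Hence $\nu$ is rotation-invariant, and it has no atom at $0$ by ergodicity.

The measure $\nu$ is thus a mixture of uniform measures on spheres of positive radius. As $d\ge2$, their Fourier transforms vanish at infinity. So does $\widehat\nu$, by dominated convergence. The same holds for every finite measure absolutely continuous with respect to $\nu$, as one sees by approximating its density by trigonometric polynomials. Therefore $\langle a_i(\cdot-v),b\rangle\to0$ for all $b\in L^2(\mu)$. Strong mixing follows by density.

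\medskip\noindent
$\bullet$ The case $k\ge3$.

Let $(v_1^{(n)},\ldots,v_k^{(n)})$ be a sequence of tuples whose mutual distances tend to infinity. We may assume that $v_1^{(n)}=0$. Let $\nu_n$ be the law of $(\cS-v_j^{(n)})_{j\le k}$ when $\cS$ has law $\mu$. It suffices to show that every weak limit $\nu$ of a subsequence equals $\mu^{\otimes k}$.

Put $L_n=\max_j|v_j^{(n)}|$. Along a further subsequence, $v_j^{(n)}/L_n\to w_j$ for each $j$. Here $w_1=0$ and some $w_j$ is non-zero. Choose a skew-symmetric matrix $Q$ such that some $Qw_j$ is non-zero. For fixed $\tau\in\R$, the rotations $r_n=\exp(\tau Q/L_n)$ tend to the identity, and
\[
r_n\cS-v_j^{(n)}=r_n\bigl((\cS-v_j^{(n)})+(v_j^{(n)}-r_n^{-1}v_j^{(n)})\bigr),\qquad v_j^{(n)}-r_n^{-1}v_j^{(n)}\to\tau Qw_j.
\]
Since $r_n\cS$ also has law $\mu$, the limit $\nu$ is invariant under the flow $(\cS_j)_j\mapsto(\cS_j+\tau Qw_j)_j$.

Let $I=\{j\mid Qw_j=0\}$. Both $I$ and its complement are non-empty. By induction, the marginals of $\nu$ on these two sets of coordinates are product measures. The flow is trivial on the first set. On the second, it is a product of mixing flows, so it is ergodic. Averaging a function of the second set of coordinates along the flow shows that the two sets are independent under $\nu$. Hence $\nu=\mu^{\otimes k}$.
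\end{proof}

By minimality, every non-empty open set of pinwheel tilings has positive measure. We obtain the following.

\begin{corollary}\label{cor:pinwheel}
The pinwheel tiling system is mixing of all orders. For all non-empty open sets $U_1,\ldots,U_k$, the intersection $\bigcap_j(U_j+v_j)$ is non-empty as soon as the $v_j$ are far enough from each other. In particular, the pinwheel is strongly mixing and topologically mixing.
\end{corollary}

\section{Conclusions}

Topologically mixing substitution actions exist in every dimension, and the pinwheel is one of them. We have not classified all topologically mixing self-affine tilings. The assumption of one expanding conjugate is essential to our proof of Lemma~\ref{lem:many}, which relies on a connected set of heights being an interval. With several expanding conjugates, this set could be a thin curve, while the proof needs it to fill a large ball. Example~\ref{ex:product} shows that weak mixing alone is not sufficient in general. It remains to decide whether it is sufficient for all self-similar tilings of the plane whose expansion has no real power.

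\end{document}
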